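\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\h}{\mathfrak h}
\newcommand{\e}{\mathbf e}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\res}{res}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[Elliptic Macdonald polynomials for root systems]
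{Hypergeometric theta functions and elliptic Macdonald polynomials for arbitrary root systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The hypergeometric theta functions of Felder and Varchenko, attached to $sl_2$ and $t=q^2$, are extended to all reduced irreducible root systems and all $t=q^{m+1}$, $m\geq1$. They are shown to form a basis of the space of q-deformed conformal blocks, to solve the qKZB heat equation and to give Macdonald polynomials in the trigonometric limit. Their modular transformations are computed.
\end{abstract}
\maketitle

\section{Introduction}

The q-deformation of conformal blocks on a torus with one marked point leads to theta functions which are related to Macdonald polynomials as affine characters are related to Weyl characters. Felder and Varchenko \cite{FV3} constructed these {\em hypergeometric theta functions} for the root system $A_1$ and the Macdonald parameter $t=q^2$. They proved that the functions form a basis of a space of theta functions with prescribed zeros, that they solve the qKZB heat equation in its integral and difference forms, and that they obey explicit modular transformation laws. They predicted the same for symmetric powers of the vector representation of $sl_{n+1}$.

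In this paper we prove these statements for every reduced irreducible root system, every $t=q^{m+1}$ with $m$ a positive integer, and every level at which the space is non-zero (Theorems \ref{t-basis}, \ref{t-heat}, \ref{t-diff} and \ref{t-mod}). We also show that the resulting {\em elliptic Macdonald polynomials} degenerate to Macdonald polynomials (Theorem \ref{t-mac}).

The results of \cite{FV3} rest on $\mathrm{SL}(3,\Z)$ identities for a one-dimensional integral $u$. These are proved in \cite{FV2} by manipulating the integrand, and their extension to the multiple integrals of \cite{FTV}, \cite{FV1} is left open there even for $sl_2$. We do not use an integral representation. We characterize $u$ by periodicity, resonance relations and its behaviour at infinity, and we prove that such a function exists for every root system (Theorem \ref{t-u}). The identities then follow from uniqueness, and the normalization at infinity fixes their constants. For $A_1$ and $m=1$ we recover the integral of \cite{FV3} (Proposition \ref{p-FV}).

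Several related constructions are known. In type $A$, Etingof and Kirillov \cite{EK} defined affine Macdonald polynomials through traces of intertwiners. Difference equations and a symmetry for trace functions, viewed as formal series, are obtained in \cite{ESV}, \cite{S2}. For $A_1$ and $m=1$, Sun \cite{S1} identified the traces with the functions of \cite{FV3}, and special values were computed in \cite{RSV}. Shiraishi \cite{Shi} introduced explicit series of type $A$ with arbitrary $t$; see \cite{LNS} for their convergence in a restricted domain and \cite{DK} for a recent proof of a difference equation. A Macdonald--Mehta identity for the series of type $A_1$ is conjectured in \cite{Sha} and proved there to first order in the elliptic parameter. To our knowledge, the integral heat equation and the modular transformation laws had been established only for $A_1$ and $m=1$.

Our function $u$ is an affine version of Chalykh's Baker--Akhiezer function \cite{C}, see also \cite{CV}, \cite{ES}, and we use his existence theorem in rank two. The cancellation of residues in pairs, and the evaluation of integrals by moving the contour to infinity, are taken from \cite{FV2}, \cite{EV}, \cite{CE}. The recursion on polar parts in Section \ref{s-constr} is in the spirit of \cite{Z}.

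Two parts of the picture proposed in \cite{FV3} are not treated here. We do not study the classical limit, and outside the case $A_1$, $m=1$ we do not identify our functions with traces or with multiple integrals.

\section{qKZB heat equation}

\subsection{Theta functions}
Let $R$ be a reduced irreducible root system of rank $r$ in a Euclidean space $\h_\R$ with complexification $\h$. We write $\lambda^2=(\lambda,\lambda)$ and assume $\alpha^2=2$ for long roots. The symbols $R_+,W,Q,P,Q^\vee,P^\vee,\rho,\rho^\vee$ have their usual meaning. We denote by $h$ the {\em dual} Coxeter number, so that $\sum_{\alpha>0}(\alpha,\lambda)^2=h\lambda^2$. We fix an integer $m\geq1$. Unless stated otherwise, the index $j$ runs over $1,\dots,m$.

Put $\e(z)=e^{2\pi iz}$. The deformation parameter is $\hbar$; it equals $-2\eta$ in the notation of \cite{FV3}. We set $q^z=\e(\hbar z)$, $\hbar_\alpha=\hbar\alpha^2/2$ and $q_\alpha=\e(\hbar_\alpha)$. The moduli $\tau,\sigma$ lie in the upper half plane, and $\Lambda_\tau=\Z+\tau\Z$.

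Let $\Theta_k(\tau)$ be the space of theta functions of level $k\in\Z_{\geq0}$. These are the entire $Q^\vee$-periodic functions on $\h$ fixed by the operators
\[
(t_\beta f)(\lambda)=\e\bigl(k(\beta,\lambda)+k\tau\beta^2/2\bigr)f(\lambda+\tau\beta),\qquad\beta\in Q^\vee .
\]
We have $\dim\Theta_k(\tau)^W=|P_+^k|$, where $P_+^k$ is the set of dominant weights of level at most $k$, see \cite[Chapter 13]{K}. If $f\in\Theta_k(\tau)$ and $f(s_\alpha\lambda)=\pm f(\lambda)$, then for all $z\in\C$, $n\in\Z$,
\begin{equation}\label{e-refl}
f(\lambda+z\alpha/2)=\pm\,\e(-knz)\,f(\lambda-z\alpha/2)\qquad\text{if }(\alpha,\lambda)\in n\tau+\Z .
\end{equation}

Let $\vartheta(z,\tau)=2\,\e(\tau/12)\sin\pi z\prod_{n\geq1}(1-\e(n\tau+z))(1-\e(n\tau-z))$ and
\begin{gather*}
\Pi_0(\lambda,\tau)=\prod_{\alpha>0}\vartheta((\alpha,\lambda),\tau),\qquad
\Pi(\lambda,\tau,\hbar)=\prod_{\alpha>0}\prod_j\vartheta((\alpha,\lambda)+j\hbar_\alpha,\tau),\\
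\cQ(\lambda,\tau,\hbar)=\frac1{\Pi(\lambda,\tau,\hbar)\,\Pi(-\lambda,\tau,\hbar)}\,.
\end{gather*}
We omit the last argument when it is $\hbar$. The function $\Pi_0$ is an anti-invariant theta function of level $h$, and $1/\cQ$ is an invariant one of level $2mh$. Put $N=m|R_+|$ and define $\varrho\in\h_\R$, $\varrho_0\in\R$ by
\[
B(\lambda)=\sum_{\alpha>0}\sum_j((\alpha,\lambda)+j\hbar_\alpha)^2=mh\lambda^2+2\hbar(\varrho,\lambda)+\varrho_0\hbar^2 .
\]
The transformation laws of $\vartheta$ give, for $\beta\in Q^\vee$ and $\ve=\pm1$,
\begin{align}
\Pi(\lambda+\tau\beta,\tau)&=\e\bigl(-mh(\beta,\lambda)-mh\tau\beta^2/2-\hbar(\varrho,\beta)\bigr)\,\Pi(\lambda,\tau),\label{e-Pi1}\\
\Pi(\ve\lambda/\tau,-1/\tau,\ve\hbar/\tau)&=(-i\ve)^N\,\e\bigl(B(\lambda)/2\tau\bigr)\,\Pi(\lambda,\tau).\label{e-Pi2}
\end{align}

\subsection{Resonance relations and integration cycles}
Let $\chi$ be a character of $\Lambda_\sigma$. An entire function $f$ is {\em resonant with multiplier $\chi$} if for all $\alpha\in R$ and all $j$
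\[
f(\mu+j\hbar\alpha/2)=\chi(\ell)^j\,f(\mu-j\hbar\alpha/2)\qquad\text{whenever }(\alpha,\mu)=\ell\in\Lambda_\sigma .
\]
We write $f\in\cR(\sigma,c)$ if $\chi(1)=1$ and $\chi(\sigma)=\e(c)$. The multiplier of a product is the product of the multipliers, and $f(-\mu)$ has the same multiplier as $f(\mu)$. The function $\e(c\mu^2/2\hbar)$ has multiplier $\ell\mapsto\e(c\ell)$. In particular
\[
\gamma(\mu)=\e(\mu^2/2\hbar)\in\cR(\sigma,\sigma).
\]

The pair $(\sigma,\hbar)$ is {\em regular} if $k\hbar_\alpha\notin\Lambda_\sigma$ for $\alpha\in R$, $k=1,\dots,2m$. A set of pairs is {\em uniformly regular} if on this set $|\hbar|$ is bounded, while $\im\sigma$ and the numbers $\dist(k\hbar_\alpha,\Lambda_\sigma)$ are bounded away from zero. For a regular pair, $\cQ(\mu,\sigma)$ has simple poles along an arrangement $\cA_\sigma$ of hyperplanes. Let
\[
d_\sigma(\mu)=\prod_{\alpha\in R}\prod_j\min\bigl(1,\dist((\alpha,\mu)+j\hbar_\alpha,\Lambda_\sigma)\bigr).
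\]
The next lemma allows us to check estimates only at a fixed distance from the poles.

\begin{lemma}\label{l-circle}
Let $\cA'\supset\cA_\sigma$ be an arrangement of hyperplanes with finitely many directions, such that at most $n$ of them meet any unit ball. There are $\epsilon,C>0$, depending only on $n$ and the directions, such that
\[
|g(\mu)|\,d_\sigma(\mu)\leq C\sup\{|g(\mu')|:\ |\mu'-\mu|\leq1,\ \dist(\mu',\cA')\geq\epsilon\}
\]
for every meromorphic $g$ whose poles are simple and lie on $\cA_\sigma$. If $g$ is entire, the factor $d_\sigma$ may be omitted.
\end{lemma}

\begin{proof}
Fix a unit vector $v$ transversal to all the hyperplanes. If $\epsilon$ is small, one of the circles $\{\mu+zv:|z|=z_0\}$, $1/2\leq z_0\leq1$, is at distance at least $\epsilon$ from $\cA'$. Multiply $g$ by the equations of those polar hyperplanes which meet the unit ball around $\mu$, and apply the maximum principle to the disc.
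\end{proof}

Let $\omega,\omega'$ be a basis of $\Lambda_\sigma$ and write $\hbar=x\omega+y\omega'$ with $x,y$ real. We call $\omega$ {\em adapted} if $mh|y|<1$. For $\zeta$ in the orbit of $\rho/h$ under $W\ltimes Q^\vee$ put
\[
\cC_\zeta=\omega'\zeta+\omega\h_\R .
\]
There is one such $\zeta$ in each alcove, and $\dist((\alpha,\zeta),\Z)\geq\alpha^2/2h$. So for adapted $\omega$ the function $d_\sigma$ has a positive lower bound on the union of these cycles. Translations by $Q^\vee+\sigma Q^\vee$ permute the cycles.

\begin{lemma}[cf. \cite{FV2}, \cite{CE}]\label{l-contour}
Let $(\sigma,\hbar)$ be regular, $\omega$ adapted and $f\in\cR(\sigma,-2mh\hbar)$. Suppose that $f\cQ\,d_\sigma$ has Gaussian decay in every region at bounded distance from $\omega\h_\R$. Then $\int_{\cC_\zeta}f\cQ\,d\mu$ does not depend on $\zeta$. If instead $\omega=1$ and $f$ is $Q^\vee$-periodic, the same holds for the integral over $\cC_\zeta/Q^\vee$.
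\end{lemma}

\begin{proof}
Let $\zeta,\zeta'$ lie in adjacent alcoves with common wall $(\alpha,\cdot)=n$. We move $\cC_\zeta$ to $\cC_{\zeta'}$ in the direction of $\alpha$, keeping the orthogonal coordinates fixed. The only poles that we cross are $(\alpha,\mu)=\ell\pm j\hbar_\alpha$ with $\ell\in n\omega'+\Z\omega$. By \eqref{e-refl} for $1/\cQ$ and the resonance relation for $f$, the residues at $\ell+j\hbar_\alpha$ and $\ell-j\hbar_\alpha$ are opposite.
\end{proof}

\subsection{The function $u$}
The triple $(\tau,\sigma,\hbar)$ is {\em regular} if the pairs $(a\tau+b\sigma,\hbar)$ are regular for all $(a,b)\in\Z_{\geq0}^2\setminus\{0\}$ and one of the following holds:
\[
\text{(A) }\im\hbar>0;\qquad
\text{(B) }\hbar\in\R,\ mh|\hbar|<1;\qquad
\text{(C) }-\im(\tau+\sigma)<mh\im\hbar<0 .
\]
A {\em good direction} for the triple is an adapted $\omega\in\Lambda_{\tau+\sigma}$ with $\im(\omega^2/\hbar)>0$. In case (C) we allow only $\omega=1$, which has these properties. In case (B) one can take $\omega=\tau+\sigma+n$ for a suitable integer $n$. In case (A) every primitive vector close enough to the line $\hbar\R$ is good, and Minkowski's theorem provides such vectors arbitrarily close to this line.

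For $\xi\in\h_\R$ let
\[
\mathsf n(\xi)=\pi m(m+1)\sum_{\alpha>0}\alpha^2\max(0,-(\alpha,\xi)).
\]
A {\em kernel} for $(\tau,\sigma,\hbar)$ is an entire function
\[
u(\lambda,\mu)=\e\bigl((\lambda,\mu)/\hbar\bigr)\,\Pi(\lambda,\tau)\,\Pi(\mu,\sigma)\,G(\lambda,\mu)
\]
on $\h\times\h$ with the following properties, in which $\xi=\im\lambda/\im\tau+\im\mu/\im\sigma$.
\begin{enumerate}
\item[(K1)] $G$ is invariant under translation by $(\beta,0)$, $(0,\beta)$ and $(\tau\beta,-\sigma\beta)$ for $\beta\in Q^\vee$.
\item[(K2)] $u(\lambda,\cdot)\in\cR(\sigma,-\tau-mh\hbar)$ and $u(\cdot,\mu)\in\cR(\tau,-\sigma-mh\hbar)$.
\item[(K3)] $|G|\,d_\tau(\lambda)d_\sigma(\mu)\leq C\exp(\mathsf n(\xi)\im\hbar)$ for some constant $C$.
\item[(K4)] $|G-1|\,d_\tau(\lambda)d_\sigma(\mu)\to0$ uniformly as $\min_{\alpha>0}(\alpha,\xi)\to+\infty$.
\end{enumerate}

\begin{thm}\label{t-u}
There is a unique family of kernels $u(\lambda,\mu,\tau,\sigma,\hbar)$, defined for all regular triples and holomorphic in $\tau,\sigma$. It has the following properties.
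\begin{enumerate}
\item[(i)] It is jointly holomorphic in all variables for $\hbar\notin\R$, and the constant in {\rm(K3)} is locally uniform there.
\item[(ii)] For $w\in W$ we have $u(w\lambda,w\mu,\tau,\sigma,\hbar)=u(\lambda,\mu,\tau,\sigma,\hbar)=u(\mu,\lambda,\sigma,\tau,\hbar)$. The function $G$ is $1$-periodic in $\tau$ and in $\sigma$.
\item[(iii)] Let $\omega$ be a good direction, and normalize $d\mu$ by $\int_{\omega\h_\R}\gamma\,d\mu=1$. Then
\begin{multline}\label{e-three}
u(\lambda,\nu,\tau,\sigma,\hbar)=\gamma(\lambda)\gamma(\nu)\int_{\cC_\zeta}u(\lambda,\mu,\tau,\tau+\sigma,\hbar)\\
\times u(-\mu,\nu,\tau+\sigma,\sigma,\hbar)\,\cQ(\mu,\tau+\sigma)\,\gamma(\mu)\,d\mu .
\end{multline}
\end{enumerate}
\end{thm}

The proof occupies Section \ref{s-constr}.

\subsection{The qKZB discrete connection}\label{ss-conn}
Suppose that
\begin{equation}\label{e-ass}
\im\hbar>0,\qquad(\tau,\hbar)\text{ is regular},\qquad\kappa\in\Z,\quad\kappa\geq(m+1)h,
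\end{equation}
and put $\sigma=\kappa\hbar$, $K=\kappa+mh$. For $A_1$ and $m=1$ these are exactly the assumptions of \cite[Theorem 3.1]{FV3}. Since $\kappa>2m$ and $\kappa>mh$, the triples $(\tau,\sigma,\pm\hbar)$ and $(\tau,\tau+\sigma,\hbar)$ are regular, and \eqref{e-ass} also holds with $\tau+\sigma$ in place of $\tau$.

The space $E_\kappa(\tau,\hbar)$ of q-deformed conformal blocks consists of the $W$-anti-invariant elements of $\Theta_K(\tau)$ that vanish on $\cA_\tau$. By \eqref{e-refl} they also vanish at the zeros of $\Pi_0$. Hence
\begin{equation}\label{e-E}
E_\kappa(\tau,\hbar)=\Pi_0\,\cQ^{-1}\,\Theta_{\kappa-(m+1)h}(\tau)^W .
\end{equation}
For $f\in E_\kappa(\tau+\sigma,\hbar)$ let
\begin{equation}\label{e-T}
T_\kappa(\tau,\hbar)f(\lambda)=\int_{\hbar\h_\R}\gamma(\lambda)\,u(\lambda,\mu,\tau,\tau+\sigma,\hbar)\,\cQ(\mu,\tau+\sigma)\,\gamma(\mu)f(-\mu)\,d\mu ,
\end{equation}
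where again $\int\gamma\,d\mu=1$. The {\em qKZB heat equation} is
\[
T_\kappa(\tau,\hbar)\,v(\cdot,\tau+\kappa\hbar)=v(\cdot,\tau).
\]

Let us check that \eqref{e-T} converges. We have $|f(\mu)|\leq C\exp(\pi K|\im\mu|^2/\im(\tau+\sigma))$. By (K3) and \eqref{e-Pi1}, at a fixed distance from $\cA_{\tau+\sigma}$ the integrand is bounded by
\begin{equation}\label{e-bound}
C\exp\Bigl(C|\mu|+\frac{\pi\kappa\,|\im\mu|^2}{\im(\tau+\sigma)}-\pi\im\frac{\mu^2}\hbar\Bigr).
\end{equation}
It is entire, so the bound holds everywhere by Lemma \ref{l-circle}. At $\mu=\hbar x$, $x\in\h_\R$, the quadratic part of the exponent is $-\pi x^2\im\hbar\,\im\tau/\im(\tau+\sigma)$. It is therefore negative definite on $\omega\h_\R$ whenever the angle between $\omega$ and $\hbar$ is small. Thus \eqref{e-T} converges, and the cycle may be replaced by $\cC_\zeta$ for such a good direction $\omega$. With this cycle, $T_\kappa$ is defined on all of $\Theta_K(\tau+\sigma)$.

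\section{Construction of the function $u$}\label{s-constr}

We first solve the resonance relations in $\mu$ by a power series in $\lambda$ and $\tau$. We then show that this series gives a kernel when $\im\tau$ is large. Finally we use \eqref{e-three} to reach all regular triples.

\subsection{Equations for polar parts}
Fix a regular pair $(\sigma,\hbar)$. Let $\hat R=R+\Z\delta$ be the set of real affine roots, with simple roots $a_0,\dots,a_r$, simple reflections $s_i$ and Weyl group $\hat W$. Let $\hat Q_+=\sum\Z_{\geq0}a_i$, with height function $\hgt$. We extend the scalar product so that $\delta$ spans its kernel. For $\beta=\bar\beta+k\delta$ with $\bar\beta\in\h_\R$ put
\[
X^\beta=\e((\bar\beta,\lambda)+k\tau),\qquad Y^\beta=\e(-(\bar\beta,\mu)+k\sigma),\qquad(\hat\rho,\beta)=(\rho,\bar\beta)+kh .
\]
For $a=\alpha+k\delta\in\hat R$ we set $q_a=q_\alpha$ and
\[
s_a\lambda=\lambda-((\alpha,\lambda)+k\tau)\alpha^\vee,\qquad s_a\mu=\mu-((\alpha,\mu)-k\sigma)\alpha^\vee .
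\]
This defines actions of $\hat W$ under which $X^\beta,Y^\beta$ go to $X^{s_a\beta},Y^{s_a\beta}$. The translations in $\hat W$ shift $(\lambda,\mu)$ by the vectors $(\tau\beta,-\sigma\beta)$, $\beta\in Q^\vee$.

Let $H_{a,j}$ be the hypersurface $Y^a=q_a^j$. By regularity, no two of the $H_{a,j}$, $a\in\hat R$, have a common component. Put
\[
D=\prod_{a>0}\prod_j(1-q_a^{-j}Y^a),\qquad b_a=\prod_j\frac{Y^a-q_a^{-j}}{1-q_a^{-j}Y^a},\qquad
(c|w)(\mu)=c(w\mu)\prod_{a>0,\ wa<0}b_a(\mu).
\]
Since $b_ab_{-a}=1$, the last formula is a right action of $\hat W$. It preserves the class of functions whose poles are simple and lie on the $H_{a,j}$ with $a>0$, as one sees for $w=s_i$. For $Q^\vee$-periodic functions $c$ of this class we consider, for $a>0$ and all $j$, the equations
\begin{equation}\label{e-main}
c-X^{ja}\,c|s_a\quad\text{has no pole along }H_{a,j}.
\end{equation}
The positive roots made negative by $s_a$ add up to $(\hat\rho,a^\vee)a$. Hence, with $f=Dc$, we have $D\cdot(c|s_a)=Y^{m(\hat\rho,a^\vee)a}f(s_a\mu)$, and \eqref{e-main} is equivalent to
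\begin{equation}\label{e-f}
f(\mu)=\bigl(q^{m(\hat\rho,a)}X^a\bigr)^jf(s_a\mu)\qquad\text{on }H_{a,j}.
\end{equation}
On $H_{a,j}$ we have $s_a\mu\equiv\mu+j\hbar\alpha$ modulo $Q^\vee$. So the system \eqref{e-main} says precisely that
\begin{equation}\label{e-res}
\e((\lambda,\mu)/\hbar)\,Y^{-m\rho}Dc\ \in\ \cR(\sigma,-\tau-mh\hbar).
\end{equation}
We also see that if $c$ satisfies \eqref{e-main} and $\nu\in Q+\Z\delta$, then
\begin{equation}\label{e-twist}
Y^\nu c\text{ satisfies \eqref{e-main} with }X^a\text{ replaced by }q^{(\nu,a)}X^a .
\end{equation}

Let $\bar\T$ be the smooth projective toric compactification of $\T=\h/P^\vee$ defined by the fan of Weyl chambers. The group $\hat W$ acts on it, and $H^1(\bar\T,\cO)=0$, see \cite{F}. Each $Y^a$ is a morphism $\bar\T\to\mathbb P^1$ whose fibres over $\C^\times$ are reduced and irreducible. We use the notation $H_{a,j}$ for these fibres too. Let $o$ be the fixed point of $\T$ at which $Y^\alpha=\infty$ for all $\alpha\in R_+$. It is the limit of $\mu$ as $\im(\alpha,\mu)\to+\infty$ for all $\alpha\in R_+$.

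Let $\cV$ be the space of rational functions on $\bar\T$ whose poles are simple and lie on the $H_{a,j}$, $a>0$. It is contained in the space $\cB$ of $Q^\vee$-periodic meromorphic functions on $\h$ with such poles and with finite norm $\|c\|=\sup|c|\,d_\sigma$. We say that $c\in\cB$ vanishes at $o$ if $c\,d_\sigma\to0$ as $\mu\to o$.

\subsection{An estimate}

\begin{lemma}\label{l-est}
There is a constant $L>1$, which can be chosen the same on any uniformly regular set, with the following properties.
\begin{enumerate}
\item[(i)] $\|c|s_a\|\leq L^{\hgt a}\|c\|$ for $c\in\cB$ and $a>0$.
\item[(ii)] Let $c,g_{a,j}\in\cB$. If $c$ vanishes at $o$ and $c-g_{a,j}$ has no pole along $H_{a,j}$ for all $a>0$ and $j$, then $\|c\|\leq L\sum\|g_{a,j}\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $b_{a_i}$ is bounded at a fixed distance from $\cA_\sigma$, and $d_\sigma$ is $\hat W$-invariant. So Lemma \ref{l-circle} gives $\|c|s_i\|\leq C\|c\|$. The length of $s_a$ is less than $2\hgt a$, and (i) follows.

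For (ii), restrict $c$ to the cylinder $\mu+2z\rho^\vee$, $z\in\C/\Z$, with $\mu$ generic. Integrate $c\,dz/(1-\e(z))$ over horizontal circles which stay away from $\cA_\sigma$. The integral tends to zero as $\im z\to+\infty$ because $c$ vanishes at $o$, and as $\im z\to-\infty$ because $c$ is bounded on these circles. Hence
\begin{equation}\label{e-pf}
c(\mu)=2\pi i\sum_{a>0,\,j}\ \sum_{z_0}\frac{\res_{z=z_0}g_{a,j}(\mu+2z\rho^\vee)}{1-\e(z_0)}\,,
\end{equation}
where $z_0$ runs over the $|(\bar a,2\rho^\vee)|$ points at which the cylinder meets $H_{a,j}$.

Parallel hyperplanes of $\cA_\sigma$ meet the line $\mu+\C\rho^\vee$ at uniformly separated points. For non-parallel hyperplanes, with roots $\alpha$ and $\alpha'$, the difference of the two values of $z$ is an affine function of $\mu$. Up to sign its linear part is $\alpha/(\alpha,2\rho^\vee)-\alpha'/(\alpha',2\rho^\vee)\neq0$. Its constant term lies in one of boundedly many cosets of $n^{-1}\Lambda_\sigma$, where $n$ depends only on $R$. Adding the zero sets of these functions to $\cA_\sigma$ gives an arrangement $\cA'$ as in Lemma \ref{l-circle}. If $\dist(\mu,\cA')\geq\epsilon$, all intersection points are separated from each other and from $z=0$. Each term of \eqref{e-pf} is then at most $C\|g_{a,j}\|$. Lemma \ref{l-circle} completes the proof.
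\end{proof}

Choose $M>1$ so large that
\begin{equation}\label{e-M}
\sum_{a>0,\,j}L^{1+\hgt a}M^{-j\hgt a}<1 .
\end{equation}

\subsection{The formal solution}
We now treat $X^{a_0},\dots,X^{a_r}$ as formal variables.

\begin{proposition}\label{p-formal}
There is a unique series $c=\sum_{\beta\in\hat Q_+}c_\beta X^\beta$, $c_\beta\in\cV$, which satisfies \eqref{e-main} and $c(o)=1$. Its coefficients are holomorphic in the regular pair $(\sigma,\hbar)$, and $\|c_\beta\|\leq M^{\hgt\beta}$.
\end{proposition}

The proof uses the following theorem of Chalykh \cite{C}, in the form given in \cite[Section 3]{CE}. {\em Let $\Phi$ be a finite reduced root system and let $q$ not be a root of unity. There is a function
\[
\psi(x,y)=q^{(x,y)}\sum\psi_{\nu\nu'}\,q^{(\nu,x)+(\nu',y)},
\]
with a finite sum over $\nu,\nu'\in m\rho_\Phi-\Z_{\geq0}\Phi_+$, such that $\psi(x,y+ja/2)=\psi(x,y-ja/2)$ whenever $a\in\Phi$ and $q^{(a,y)}=1$, and such that the coefficient of $q^{(m\rho_\Phi,x)}$ in the sum is $\prod_{a\in\Phi_+}\prod_j\bigl(q_a^{-j/2}q^{(a,y)/2}-q_a^{j/2}q^{-(a,y)/2}\bigr)$.}

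Substitute $X^a=q^{-(a,x)}$, $Y^a=q^{(a,y)}$ and remove a monomial factor. We obtain a polynomial $f_\Phi$ in $X$, whose coefficients are Laurent polynomials in $Y$, with constant term $D_\Phi=\prod_{a\in\Phi_+}\prod_j(1-q_a^{-j}Y^a)$. It satisfies \eqref{e-f} for $a\in\Phi_+$, with $\rho_\Phi$ in place of $\hat\rho$.

\begin{proof}[Proof of Proposition \ref{p-formal}]
A lowest non-zero coefficient of a solution has no poles, so it is constant. Thus a solution is determined by its value at any one fixed point of $\T$. This proves uniqueness. The bound follows by induction from Lemma \ref{l-est} and \eqref{e-M}.

For existence, assume first that $1,\sigma,\hbar$ are linearly independent over $\mathbb Q$. Set $c_0=1$ and suppose that the coefficients of height less than $\hgt\beta$ have been found. We need a function whose polar part along each $H_{a,j}$, $a>0$, is that of $c_{\beta-ja}|s_a$. Let $Z$ be the sum of the $H_{a,j}$ with $\beta-ja\in\hat Q_+$. The prescribed polar parts form a rational section of the line bundle $\cO(Z)/\cO$ on $Z$. If this section is regular, it lifts to $\cO(Z)$ because $H^1(\bar\T,\cO)=0$, and we subtract a constant to get $c_\beta(o)=0$. The hypersurface $Z$ is Cohen--Macaulay, so regularity need only be checked in codimension one in $Z$. It therefore suffices to realize the polar parts near a very general point $\mu_0$ of each irreducible subvariety $S\subset Z$ of codimension two in $\bar\T$.

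If $S$ lies on only one $H_{a,j}$ with $a>0$, then $c_{\beta-ja}|s_a$ does this. Suppose that $S$ lies on two of them. Their finite roots are not proportional. Their intersection meets each boundary orbit in codimension at least two, so $\mu_0\in\T$. Let
\[
\Phi=\{b\in\hat R:\ Y^b(\mu_0)\in q_b^{\Z}\}.
\]
This set is closed under its own reflections. By the choice of $\mu_0$, its projection to $R$ spans a plane. By the assumption on $\sigma,\hbar$, its span does not contain $\delta$. Hence $\Phi$ is a finite root system of rank two, with the positive system inherited from $\hat R$. Any $H_{b,j}$ which meets the finite orbit $W_\Phi\mu_0$ has $b\in\Phi$.

Let $A$ be the ring of germs of holomorphic functions along this orbit. Call a series $f=\sum f_{\beta'}X^{\beta'}$, $f_{\beta'}\in A$, a local solution if it satisfies \eqref{e-f} for $a\in\Phi_+$. Local solutions form a module over $A^{W_\Phi}$. By \eqref{e-twist}, for each $\nu\in Q$ a rescaling of $X$ turns $Y^\nu f_\Phi$ into a local solution with constant term $Y^\nu D_\Phi$. The $Y^\nu$ generate $A$ over $A^{W_\Phi}$, since $\T\to\T/W_\Phi$ is finite. So every element of $D_\Phi A$ is the constant term of a local solution.

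The part of $Dc$ already constructed satisfies \eqref{e-f} in heights less than $\hgt\beta$. The lowest coefficients of any such truncated solution vanish on the $H_{a,j}$, $a\in\Phi_+$, and so belong to $D_\Phi A$. We remove them by subtracting local solutions multiplied by monomials in $X$, and repeat. After finitely many steps we obtain a local solution $f$ which agrees with $Dc$ in heights less than $\hgt\beta$. Then $f_\beta/D$ has the required polar parts near $\mu_0$.

It remains to remove the assumption on $\sigma,\hbar$. The product of $c_\beta$ with the equations $1-q_a^{-j}Y^a$ of the components of $Z$ is a Laurent polynomial with exponents in a fixed polytope. Near any regular pair, formula \eqref{e-pf} and induction on $\hgt\beta$ show that its value at a generic $\mu$ extends holomorphically in $(\sigma,\hbar)$. Finitely many such values determine its coefficients, so these extend too. The equations \eqref{e-main} persist by continuity.
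\end{proof}

\subsection{Affine Weyl group symmetry}
For a fixed point $z$ of $\T$ put $\epsilon_z(a)=1$ if $Y^a(z)=\infty$, and $\epsilon_z(a)=-1$ if $Y^a(z)=0$. Let
\[
\Pi^z=\prod_{a>0}\prod_j\bigl(1-q_a^{j\epsilon_z(a)}X^a\bigr),\qquad\phi=\Pi^oc=\sum\phi_\beta X^\beta .
\]
Fix $i\in\{0,\dots,r\}$ and write $t=X^{a_i}$, $y=Y^{a_i}$, $q_i=q_{a_i}$. A series is {\em $i$-finite} if it is a power series in the $X^{a_n}$, $n\neq i$, whose coefficients are Laurent polynomials in $t$. The reflection $s_i$ acts on such series by $X^\beta\mapsto X^{s_i\beta}$. The uniqueness argument above applies to them as well.

\begin{proposition}\label{p-sym}
The series $\phi$ is $i$-finite and
\begin{gather}
\phi=t^m\,s_i(\phi|s_i),\label{e-sym}\\
\phi=y^k\,\phi|s_i\qquad\text{at }t=q_i^k,\quad k=1,\dots,m.\label{e-dual}
\end{gather}
\end{proposition}

\begin{proof}
Put $a'=s_ia$ for positive $a\neq a_i$, and $a_i'=a_i$. If $g$ satisfies the equation \eqref{e-main} with label $(a,j)$, then $s_i(g|s_i)$ satisfies the one with label $(a',j)$. For $a\ne a_i$ this follows from $s_as_i=s_is_{a'}$, and for $a=a_i$ it is immediate. At $t=q_i^k$, $k\in\Z$, we have $X^{s_ia}=q^{-k(a_i,a)}X^a$. So by \eqref{e-twist} the involution $\iota_kg=y^k\,g|s_i$ permutes the specialized equations in the same way. Finally, a direct computation gives
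\begin{equation}\label{e-vertex}
t^m\,b_{a_i}(z)\,s_i(\Pi^{s_iz})=\Pi^z .
\end{equation}

{\em Step 1: rank one.} Let $R=A_1$. We show that $\phi$ is $i$-finite and that $\phi(o')=\Pi^{o'}$ at the second fixed point $o'$.

Put $v=X^{a_{1-i}}$ and fix $n\geq1$. Let $\Sigma$ consist of $a_i$ and the roots $\pm a_i+l\delta$, $1\leq l\leq n$. Let $V\subset\cV$ be the space of functions with poles only on $H_{a,j}$, $a\in\Sigma$. It has dimension $m(2n+1)+1$. The equations with $a\in\Sigma$ are $\dim V-1$ linear forms on $V$, polynomial in $t,v$. Their maximal minors give a solution $C\in V[t,v]$. For $z=o,o'$, the value $C(z)$ is the determinant obtained by adjoining evaluation at $z$ to these forms. At $v=0$ it is a polynomial in $t$ of degree at most $m(m+1)/2$ with non-zero constant term. In particular
\[
c\equiv C/C(o)\pmod{v^{n+1}} .
\]

The elements of $V$ are the functions $f(y)/\prod_{a\in\Sigma}\prod_j(1-q^{-j}Y^a)$, where $f$ is a Laurent polynomial with exponents in $[-mn,mn+m]$. The involution $\iota_k$ replaces $f(y)$ by $y^{m+k}f(1/y)$. For $|k|\leq m$ its fixed vectors in $V$ form a space of dimension $mn+e_k+1$, where $e_k=\lfloor(m-|k|)/2\rfloor$. They vanish at $y=0$ if $k>0$, and at $y=\infty$ if $k<0$. At $t=q^k$ they satisfy the equations $(a_i,j)$, and the other $2mn$ equations coincide on them in pairs. So at $t=q^k$ there are at least $e_k+1$ independent fixed solutions, for every $v$.

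A determinant vanishes to an order which is at least the corank of its matrix. Hence $C$ is divisible by $g(t)=\prod_{|k|\leq m}(1-q^{-k}t)^{e_k}$, and
\[
C(z)=g(t)\prod_j\bigl(1-q^{j\epsilon_z(a_i)}t\bigr)\cdot U_z,\qquad U_z\in\C[t,v].
\]
Now $\sum e_k=m(m-1)/2$. Comparing degrees at $v=0$, we see that $U_z(t,0)$ is a non-zero constant. So $U_z$ is invertible in $\C[t][[v]]$. Since $n$ is arbitrary, $\phi$ is $i$-finite and $E=\phi(o')/\Pi^{o'}$ lies in $1+v\,\C[t][[v]]$.

The series $\tilde\phi=t^ms_i(\phi|s_i)$ is a solution, so $\phi(o)\tilde\phi=\tilde\phi(o)\phi$ by uniqueness. By \eqref{e-vertex} we have $\tilde\phi(o)=\Pi^os_i(E)$ and $\tilde\phi(o')=\Pi^{o'}$. Evaluation at $o'$ gives $E\,s_i(E)=1$. This holds for $i=0$ and $i=1$. Therefore the support of $\log E$ is a $\hat W$-stable subset of $\hat Q_+$, and so lies in $\Z\delta$. Then $\log E$ is both invariant and anti-invariant under $s_i$, and $E=1$.

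{\em Step 2: proof of \eqref{e-sym}.} Now let $R$ be arbitrary. Two chambers adjacent along the wall of a root $\alpha$ give fixed points $z,z'$ joined by an invariant curve. On this curve $Y^\alpha$ is a coordinate, and $Y^b$ is identically $0$ or $\infty$ if $\bar b\neq\pm\alpha$. Let $\bar a=\pm\alpha$. Then $s_a$ preserves the curve. The positive roots $b$ with $s_ab<0$ and $\bar b\neq\pm\alpha$ come in pairs $b,-s_ab$, and the corresponding factors in $\phi|s_a$ cancel on the curve. So the restriction of $\phi$ solves the rank one system with parameter $\hbar_\alpha$.

Suppose that $\phi(z)=\Pi^z$. By uniqueness and Step 1, the restriction is the product of the rank one series $\phi$ and of the factors of $\Pi^z$ with $\bar a\neq\pm\alpha$. In particular $\phi(z')=\Pi^{z'}$. Starting from $o$, we obtain these statements for all fixed points and all invariant curves.

Let $\beta$ be a combination of the $a_n$, $n\neq i$. We show by induction on $\hgt\beta$ that $\phi_{\beta+la_i}=0$ for large $l$. Only finitely many roots $a\neq a_i$ can give poles of these coefficients. By \eqref{e-main} and the induction hypothesis, these poles are absent for large $l$. Then $\phi_{\beta+la_i}$ has poles only on fibres of $y$, so it is a function of $y$. It is thus determined by its restriction to an invariant curve on which $y$ is a coordinate. That restriction vanishes for large $l$ by Step 1. Hence $\phi$ is $i$-finite. Both sides of \eqref{e-sym} are solutions, and they agree at $o$ by \eqref{e-vertex}. So they are equal.

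{\em Step 3: proof of \eqref{e-dual}.} At $t=q_i^k$ the series $g=\phi-\iota_k\phi$ satisfies all the equations \eqref{e-main}, and $g|s_i=-y^{-k}g$. The equation $(a_i,j)$ says that $(1+q_i^{jk}y^{-k})g$ has no pole at $y=q_i^j$, so $g$ has none. Suppose that $g\neq0$, and let $g_0$ be a lowest non-zero coefficient with respect to the $X^{a_n}$, $n\neq i$. It has no pole on any $H_{a,j}$, so it is a polynomial in $y$ of degree at most $k$. It satisfies $b_{a_i}\,g_0(1/y)=-y^{-k}g_0(y)$. Hence it vanishes at the $m+1$ points $y=1,q_i^{-1},\dots,q_i^{-m}$. This contradicts $k\leq m$.
\end{proof}

\subsection{The kernel for large $\tau$}
We say that $\tau$ is {\em large} relative to $(\sigma,\hbar)$ if $(\tau,\hbar)$ is regular and $|\e(\tau)|M^{\hgt\delta}<1$, for some $M$ satisfying \eqref{e-M} on a neighbourhood of $(\sigma,\hbar)$.

\begin{proposition}\label{p-large}
Let $\tau$ be large relative to $(\sigma,\hbar)$. Then there is a kernel $u$. It is holomorphic in the parameters, satisfies {\rm(K3)} locally uniformly, and $u(w\lambda,w\mu)=u(\lambda,\mu)$ for $w\in W$.

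Moreover, let $u'$ be an entire function, with associated function $G'$. Suppose that $G'$ is $Q^\vee$-periodic in $\mu$, that $u'(\lambda,\cdot)\in\cR(\sigma,-\tau-mh\hbar)$, and that {\rm(K3)} and {\rm(K4)} hold. Then $u'=u$.
\end{proposition}

\begin{proof}
By \eqref{e-sym}, the support of $\phi$ is stable under the maps $\beta\mapsto s_i\beta+ma_i$. These preserve $\beta^2-2m(\hat\rho,\beta)$. At a point of minimal height in an orbit we have $(\beta,a_i)\leq m(\hat\rho,a_i)$ for all $i$, so this invariant is non-positive. Thus $\beta=\bar\beta+n\delta$ lies in the support only if
\[
(\bar\beta-m\rho)^2\leq m^2\rho^2+2mhn .
\]
Also $\|\phi_\beta\|\leq CM^{\hgt\beta}$, since $\Pi^o$ converges in the unit polydisc. Therefore $\sum\|\phi_\beta\|\,|X^\beta|$ converges for all $\lambda$, locally uniformly in $\lambda$ and the parameters. Put
\[
\cN=\prod_{\alpha>0}\prod_{k\geq1}\prod_j\frac{1-q_\alpha^{j}Y^{-\alpha+k\delta}}{1-q_\alpha^{-j}Y^{-\alpha+k\delta}},\qquad G=\frac{\phi}{\Pi^o\cN}\,.
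\]
Up to non-zero factors independent of $\lambda,\mu$, we have $\Pi(\lambda,\tau)=X^{-m\rho}\Pi^o$ and $\Pi(\mu,\sigma)=Y^{-m\rho}D\cN$. So $u$ is a constant multiple of the entire function $\e((\lambda,\mu)/\hbar)X^{-m\rho}Y^{-m\rho}D\phi$.

By \eqref{e-sym} the function
\[
F=D\phi\,\prod_{a>0}(1-X^a)^{-m}(1-Y^a)^{-m}
\]
is invariant under the diagonal action of $\hat W$. Up to a constant, $u$ equals
\[
\e((\lambda,\mu)/\hbar)\,\Pi_0(\lambda,\tau)^m\,\Pi_0(\mu,\sigma)^m\,F .
\]
This gives $W$-invariance and, together with \eqref{e-Pi1}, property (K1).

The first half of (K2) is \eqref{e-res}. By \eqref{e-dual} and the invariance of $F$,
\[
F(\lambda,\mu)=(-1)^mY^{ja}F(s_a\lambda,\mu)\qquad\text{on }X^a=q_a^j
\]
for simple $a$, and hence for all $a\in\hat R$. In terms of $f=D\phi$ this is \eqref{e-f} with $X$ and $Y$ exchanged. It gives the second half of (K2).

By (K1) it suffices to prove (K3) and (K4) for bounded $\lambda$. Then $\|\phi\|$ and $d_\tau/\Pi^o$ are bounded, and $\phi-\Pi^o$ vanishes at $o$, uniformly in $\lambda$. The factor of $\cN$ with given $\alpha,k$ tends to $1$ or to $q_\alpha^{m(m+1)}$ as $Y^{-\alpha+k\delta}$ tends to $0$ or to $\infty$. Hence $\cN\to1$ at $o$, and at a fixed distance from $\cA_\sigma$
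\begin{equation}\label{e-N}
C^{-1}\leq|\cN|\exp\bigl(\mathsf n(\im\mu/\im\sigma)\im\hbar\bigr)\leq C .
\end{equation}
With Lemma \ref{l-circle} this proves (K3) and (K4).

For the last statement, take $\lambda\notin\cA_\tau$ with $|X^{a_i}|<1/M$ for all $i$. Such $\lambda$ form a non-empty open set. By \eqref{e-N} and \eqref{e-res}, the function $\cN\cdot(G-G')$ of $\mu$ lies in $\cB$, vanishes at $o$ and solves \eqref{e-main}. It is zero by Lemma \ref{l-est} and \eqref{e-M}.
\end{proof}

\subsection{Analytic continuation}

\begin{lemma}\label{l-comp}
Let $(\tau,\sigma,\hbar)$ be regular and let $u_1,u_2$ be kernels for $(\tau,\tau+\sigma,\hbar)$ and $(\tau+\sigma,\sigma,\hbar)$. Let $\omega\in\Lambda_{\tau+\sigma}$ be adapted, with $\im(\omega^2/\hbar)>0$. Then the right hand side of \eqref{e-three}, formed with $u_1$ and $u_2$, is a kernel for $(\tau,\sigma,\hbar)$. Holomorphic dependence on the parameters, together with local uniformity of {\rm(K3)}, is inherited from $u_1,u_2$.
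\end{lemma}

\begin{proof}
In terms of the functions $G$ the formula reads
\[
G(\lambda,\nu)=\int_{\cC_\zeta}\gamma(\mu+\lambda-\nu)\,G_1(\lambda,\mu)\,G_2(-\mu,\nu)\,d\mu .
\]
By (K3) and Lemma \ref{l-circle} the integral \eqref{e-three} converges locally uniformly, so it is entire in $\lambda,\nu$. By (K2) we have $u_1(\lambda,\mu)u_2(-\mu,\nu)\gamma(\mu)\in\cR(\tau+\sigma,-2mh\hbar)$ as a function of $\mu$. So by Lemma \ref{l-contour} the integral does not depend on $\zeta$. The three invariances in (K1) now follow by shifting $\mu$ by $-\beta$, $\beta$ and $-(\tau+\sigma)\beta$. Property (K2) follows from (K2) for $u_1,u_2$ and the multipliers of $\gamma(\lambda),\gamma(\nu)$.

Choose $\zeta$ so that $\cC_\zeta$ passes at bounded distance from $\nu-\lambda$, and put $\mu=\nu-\lambda+z$. On the cycle $|\gamma(z)|\leq Ce^{-|z|^2/C}$, and $d_{\tau+\sigma}(\mu)$ is bounded below. The vectors $\xi_1,\xi_2,\xi$ attached to $G_1,G_2,G$ satisfy
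\[
\xi_1=\frac{\im\sigma}{\im(\tau+\sigma)}\,\xi+O(|z|),\qquad\xi_2=\frac{\im\tau}{\im(\tau+\sigma)}\,\xi+O(|z|).
\]
The function $\mathsf n$ is Lipschitz and positively homogeneous. Hence $\mathsf n(\xi_1)+\mathsf n(\xi_2)=\mathsf n(\xi)+O(|z|)$, which gives (K3). Finally $G-1=\int\gamma(z)(G_1G_2-1)\,dz$, and (K4) follows by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-u}]
Call a regular triple {\em terminal} if one of its two moduli is large relative to the other and $\hbar$. The definition of a kernel is symmetric in $(\lambda,\tau)$ and $(\mu,\sigma)$. So by Proposition \ref{p-large} a terminal triple has exactly one kernel.

Call $(\tau,\tau+\sigma,\hbar)$ and $(\tau+\sigma,\sigma,\hbar)$ the children of $(\tau,\sigma,\hbar)$. The children of a regular triple are regular. As the triple varies in a compact set of regular triples, the pairs $(a\tau+b\sigma,\hbar)$ form a uniformly regular set. In each descendant of generation $n$, one modulus has imaginary part at least $n\min(\im\tau,\im\sigma)$. So for large $n$ all these descendants are terminal.

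Choose a good direction for the triple and for each descendant of generation less than $n$. Applying Lemma \ref{l-comp} repeatedly, we obtain a kernel. The same choices, that is, the same integer coordinates of the vectors $\omega$, give a holomorphic family of kernels on a neighbourhood of the triple. Increasing $n$ and making further choices does not change the result, because kernels of terminal triples are unique.

We claim that the result does not depend on the directions either. In case (C) there is no choice. In case (A) consider the path
\[
\tau_s=\re\tau+is\im\tau,\quad\sigma_s=\re\sigma+is\im\sigma,\quad\hbar_s=s^{-1}\re\hbar+i\im\hbar,\qquad s\geq1 .
\]
A lattice vector $\omega=\omega_1+i\omega_2$ becomes $\omega_s=\omega_1+is\omega_2$. The number $y$ in the definition of adaptedness becomes $y/s$. The quantity
\[
\im(\omega_s^2\,\overline{\hbar_s})=2\omega_1\omega_2\re\hbar+(s^2\omega_2^2-\omega_1^2)\im\hbar
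\]
does not decrease. So good directions stay good along the path, for all descendants. The excluded hyperplanes have real codimension two, so for almost all initial triples the whole path is regular. For large $s$ the triple is terminal, and we stop the path there. Extend two given systems of choices to a generation which is terminal all along the path. They give two holomorphic families near the path which agree near its end, and hence near its beginning. By continuity the claim holds for all triples of type (A), and then for those of type (B).

We have obtained a family of kernels which satisfies (i) and, by construction, (iii). For fixed $\hbar$ the regular triples form a connected set containing an open set of terminal triples. This proves uniqueness, and extends $W$-invariance to all regular triples. The other statements in (ii) follow from uniqueness.
\end{proof}

\section{Hypergeometric theta functions}

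In this section and the next we assume \eqref{e-ass} and put $\sigma=\kappa\hbar$, $K=\kappa+mh$.

\subsection{Definition}
A weight $\nu\in P$ is {\em admissible} if $(\alpha,\nu)+j\alpha^2/2\notin\kappa\Z$ for all $\alpha\in R$ and all $j$. This means that $\hbar\nu\notin\cA_\sigma$. Let
\[
P_\kappa=(m+1)\rho+P_+^{\kappa-(m+1)h}.
\]
Every $l\in P_\kappa$ is admissible, and $l/\kappa$ lies in the open fundamental alcove. For admissible $\nu$ and $l$ set
\begin{gather*}
U_\nu(\lambda,\tau,\hbar)=u(\lambda,\hbar\nu,\tau,\sigma,\hbar)\,\cQ(\hbar\nu,\sigma)\,\e\Bigl(\frac{\tau-mh\hbar}{2\kappa}\,\nu^2\Bigr),\\
\widetilde\Delta_{l,\kappa}=\sum_{\nu\in l+\kappa Q^\vee}U_\nu,\qquad
\Delta_{l,\kappa}=\sum_{w\in W}\sgn(w)\,\widetilde\Delta_{wl,\kappa}.
\end{gather*}
Following \cite{FV3}, we call $\Delta_{l,\kappa}$ a {\em hypergeometric theta function}.

\begin{thm}\label{t-basis}\
\begin{enumerate}
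\item[(i)] For admissible $l$ the series $\widetilde\Delta_{l,\kappa}$ converges absolutely, locally uniformly in $\lambda,\tau,\hbar$, to an element of $\Theta_K(\tau)$. Moreover $\Delta_{l,\kappa}\in E_\kappa(\tau,\hbar)$.
\item[(ii)] For $l,n\in P_\kappa$, with the Haar measure of total mass one,
\begin{equation}\label{e-orth}
\int_{\h_\R/Q^\vee}u(\lambda,\hbar n,\tau,\sigma,-\hbar)\,\Delta_{l,\kappa}(\lambda,\tau,\hbar)\,\cQ(\lambda,\tau)\,d\lambda
=\delta_{l,n}\,\e\Bigl(\frac{\tau-mh\hbar}{2\kappa}\,n^2\Bigr).
\end{equation}
\item[(iii)] The functions $\Delta_{l,\kappa}$, $l\in P_\kappa$, are a basis of $E_\kappa(\tau,\hbar)$.
\end{enumerate}
\end{thm}

\begin{proof}
We have
\begin{equation}\label{e-Unu}
U_\nu=\e\Bigl((\lambda,\nu)+\frac{\tau-mh\hbar}{2\kappa}\,\nu^2\Bigr)\frac{\Pi(\lambda,\tau)}{\Pi(-\hbar\nu,\sigma)}\,G(\lambda,\hbar\nu).
\end{equation}
By (K1) and \eqref{e-Pi1}, this function is $Q^\vee$-periodic and $t_\beta U_\nu=U_{\nu+\kappa\beta}$, where $t_\beta$ is taken at level $K$. By (K3),
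\[
|U_l|\leq C\exp\bigl(C|\im\lambda|+\pi mh|\im\lambda|^2/\im\tau\bigr).
\]
Since $K>mh$, the series $\widetilde\Delta_{l,\kappa}=\sum_\beta t_\beta U_l$ converges to a theta function. The function $\Delta_{l,\kappa}$ is anti-invariant by Theorem \ref{t-u}(ii), and it lies in $\cR(\tau,-K\hbar)$ by (K2). This resonance relation differs by a sign from \eqref{e-refl} with $z=j\hbar$. So $\Delta_{l,\kappa}$ vanishes on $\cA_\tau$. This proves (i).

The integrand in \eqref{e-orth} is entire in $\lambda$, and both sides are holomorphic in $\tau$. We may therefore assume $\im\tau>mh\im\hbar$, so that $\omega=1$ is adapted for $\Lambda_\tau$. We move the cycle to $\cC_\zeta/Q^\vee$ and integrate term by term. Let $G^-$ be the function $G$ for $(\tau,\sigma,-\hbar)$. The contribution of $U_\nu$ is
\[
\e\Bigl(\frac{\tau-mh\hbar}{2\kappa}\,\nu^2\Bigr)\frac{\Pi(-\hbar n,\sigma)}{\Pi(-\hbar\nu,\sigma)}
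\int_{\cC_\zeta/Q^\vee}\e((\lambda,\nu-n))\,G^-(\lambda,\hbar n)\,G(\lambda,\hbar\nu)\,d\lambda .
\]
Property (K2) for $-\hbar$ says that $u(\cdot,\mu,\tau,\sigma,-\hbar)\in\cR(\tau,\sigma-mh\hbar)$, where $\cR$ refers to $\hbar$. So by Lemma \ref{l-contour} the integral does not depend on $\zeta$. By (K3) the product $G^-G$ is bounded on the union of the cycles. If $\nu\neq n$, we let $(\zeta,\nu-n)\to+\infty$ and get zero. If $\nu=n$, we let $\zeta$ tend to infinity deep in the dominant chamber, and the integral equals $1$ by (K4). Finally, $n\in wl+\kappa Q^\vee$ only if $w=1$ and $l=n$. This proves (ii).

By (ii) the functions $\Delta_{l,\kappa}$, $l\in P_\kappa$, are linearly independent. By \eqref{e-E} their number is $\dim E_\kappa(\tau,\hbar)$.
\end{proof}

\subsection{Solutions of the qKZB heat equation}

\begin{thm}\label{t-heat}
For every admissible $l$,
\begin{align*}
T_\kappa(\tau,\hbar)\,\widetilde\Delta_{l,\kappa}(\cdot,\tau+\kappa\hbar,\hbar)&=\widetilde\Delta_{l,\kappa}(\cdot,\tau,\hbar),\\
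T_\kappa(\tau,\hbar)\,\Delta_{l,\kappa}(\cdot,\tau+\kappa\hbar,\hbar)&=\Delta_{l,\kappa}(\cdot,\tau,\hbar).
\end{align*}
In particular $T_\kappa(\tau,\hbar)$ is an isomorphism from $E_\kappa(\tau+\kappa\hbar,\hbar)$ onto $E_\kappa(\tau,\hbar)$.
\end{thm}

\begin{proof}
We use the cycle $\cC_\zeta$ of Section \ref{ss-conn}. Since $\gamma(\hbar\nu)=\e(\sigma\nu^2/2\kappa)$, identity \eqref{e-three} says that each $U_\nu$ solves the heat equation. By the proof of Theorem \ref{t-basis}, the function
\[
\exp\bigl(-\pi K|\im\mu|^2/\im(\tau+\sigma)\bigr)\sum_{\nu\in l+\kappa Q^\vee}|U_\nu(\mu,\tau+\sigma,\hbar)|
\]
is continuous and periodic under $Q^\vee+(\tau+\sigma)Q^\vee$, hence bounded. So \eqref{e-bound} allows us to exchange summation and integration. The last claim follows from Theorem \ref{t-basis}(iii).
\end{proof}

\subsection{The difference form of the equation}
Let $g(\mu)$ denote the integrand in \eqref{e-T}. Define a difference operator of infinite order by
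\[
\bar T_\kappa(\tau,\hbar)f(\lambda)=\Bigl(\sum_{\nu\in P}q^{\nu^2/2}\Bigr)^{-1}\sum_{\nu\in P}g(-\lambda+\hbar\nu),
\]
whenever the first sum is non-zero.

\begin{thm}\label{t-diff}
On $E_\kappa(\tau+\kappa\hbar,\hbar)$ we have $\bar T_\kappa=T_\kappa$. Hence the functions $\Delta_{l,\kappa}$ also solve the heat equation with $\bar T_\kappa$ in place of $T_\kappa$.
\end{thm}

\begin{proof}
By \eqref{e-bound} the sum $S(\mu)=\sum_{\nu\in P}g(\mu+\hbar\nu)$ is entire. The quotient $S(\mu)/\gamma(\lambda+\mu)$ is $Q^\vee$-periodic. Its Fourier expansion gives $S(\mu)=\sum_{\nu\in P}c_\nu\,\gamma(\lambda+\mu+\hbar\nu)$. Since $S$ is $\hbar P$-periodic, all $c_\nu$ are equal. Integration over $\hbar\h_\R/\hbar P$ shows that their value is $\int g\,d\mu$. Now put $\mu=-\lambda$.
\end{proof}

\section{Modular transformation properties}

\subsection{Formulas}

\begin{thm}\label{t-mod}
Let $l\in P_\kappa$.
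\begin{enumerate}
\item[(i)] $\Delta_{l,\kappa}(\lambda,\tau+1,\hbar)=\e(l^2/2\kappa+N/12)\,\Delta_{l,\kappa}(\lambda,\tau,\hbar)$.
\item[(ii)] Suppose that $\im(\hbar/\tau)\neq0$, and let $\ve=\pm1$ be its sign. Then
\begin{equation}\label{e-mod}
\e\Bigl(-\frac{K\lambda^2}{2\tau}\Bigr)\Delta_{l,\kappa}\Bigl(\frac{\ve\lambda}\tau,-\frac1\tau,\frac{\ve\hbar}\tau\Bigr)
=C^\ve\sum_{n\in P_\kappa}\Delta_{n,\kappa}(\lambda,\tau,\hbar)\,S^\ve_{n,l},
\end{equation}
where, with the principal branch of the power,
\begin{align*}
S^\ve_{n,l}&=\cQ\Bigl(\frac l\kappa,-\frac{\ve\tau}\sigma,\frac\ve\kappa\Bigr)\sum_{w\in W}\sgn(w)\,
u\Bigl(-\frac{\ve n}\kappa,\frac{\ve wl}\kappa,-\frac1\sigma,-\frac{\ve\tau}\sigma,\frac\ve\kappa\Bigr),\\
C^\ve&=\frac{(-i\ve)^N}{|P/Q^\vee|^{1/2}}\Bigl(\frac\tau{i\kappa}\Bigr)^{r/2}
\e\Bigl(\frac{\hbar^3\varrho^2+\varrho_0\hbar^2(\sigma-\tau+\ve)}{2\tau\sigma}\Bigr).
\end{align*}
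\end{enumerate}
\end{thm}

The triple occurring in $S^\ve$ is regular of type (B), because $\kappa>mh$. By Theorem \ref{t-u}(ii) the matrix $\e(-\ve N\tau/12\sigma)S^\ve$ does not change under $\tau\mapsto\tau+\sigma$. So, up to an explicit scalar factor, the left hand side of \eqref{e-mod} is again a solution of the heat equation.

Part (i) follows from \eqref{e-Unu} and the periodicity of $G$ in $\tau$. Both sides of \eqref{e-mod} are holomorphic in $\tau$ on the sector $\im\tau>0$, $\ve\im(\hbar/\tau)>0$, with a discrete set removed. To prove (ii) we may therefore assume that
\begin{equation}\label{e-far}
\im\tau>mh\im\hbar,\qquad-\ve\tau/\sigma\text{ is large relative to }(-1/\sigma,\ve/\kappa).
\end{equation}
These conditions hold far out on any ray of the sector.

\subsection{A modular relation for the function $u$}
Put
\begin{gather*}
u_A=u(\lambda,\mu,\tau,\sigma,-\hbar),\qquad
u_B=u\Bigl(\frac{\ve\lambda}\tau,\frac{\ve\nu}\tau,-\frac1\tau,\frac{\ve\sigma}\tau,\frac{\ve\hbar}\tau\Bigr),\\
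u_C=u\Bigl(-\frac{\ve\mu}\sigma,\frac{\ve\nu}\sigma,-\frac1\sigma,-\frac{\ve\tau}\sigma,\frac\ve\kappa\Bigr).
\end{gather*}
We mark the corresponding functions $G$ and vectors $\xi$ with the same subscripts.

\begin{proposition}\label{p-modu}
Assume \eqref{e-far}. Let $\cC_\zeta=\tau\zeta+\h_\R$, with the Euclidean measure. Then for all $\mu,\nu\in\h$
\begin{equation}\label{e-modu}
\int_{\cC_\zeta}u_A\,u_B\,\e\Bigl(-\frac{K\lambda^2}{2\tau}\Bigr)\cQ(\lambda,\tau)\,d\lambda
=(i\ve)^N\Bigl(\frac\tau{i\kappa}\Bigr)^{r/2}\e(\Psi)\,u_C,
\end{equation}
where
\[
\Psi=\frac{(\tau-mh\hbar)\mu^2}{2\hbar\sigma}+\frac{(1-\ve mh\hbar)\nu^2}{2\hbar\tau\sigma}
+\frac{\hbar^3\varrho^2+\varrho_0\hbar^2(\sigma-\tau-\ve)}{2\tau\sigma}\,.
\]
\end{proposition}

\begin{proof}
Define a function $u'$ by \eqref{e-modu}, with $u'$ in place of $u_C$. We check that it satisfies the hypotheses of the uniqueness statement in Proposition \ref{p-large}, with the roles of the two variables exchanged.

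Let $\Pi_B(\nu)$ and $\Pi_C(\nu)$ be the $\nu$-dependent factors $\Pi$ of $u_B$ and $u_C$, and let $\Pi_C'(\mu)$ be the $\mu$-dependent factor of $u_C$. By \eqref{e-Pi2},
\begin{equation}\label{e-PiC}
\Pi'_C(\mu)=(-i\ve)^N\e\Bigl(\frac{B(-\mu)}{2\sigma}\Bigr)\Pi(-\mu,\sigma),\qquad
\Pi_C(\nu)=(-i\ve)^N\e\Bigl(\frac{\ve B(\nu)}{2\tau\sigma}\Bigr)\Pi_B(\nu).
\end{equation}
Put $\lambda_0=(\ve\nu-\tau\mu+\hbar^2\varrho)/\sigma$. By \eqref{e-Pi2} again, the integrand in \eqref{e-modu} equals
\[
(-i\ve)^N\,\Pi(-\mu,\sigma)\,\Pi_B(\nu)\,\e\Bigl(\frac{\varrho_0\hbar^2+\kappa\lambda_0^2-\kappa(\lambda-\lambda_0)^2}{2\tau}\Bigr)G_AG_B .
\]
It has Gaussian decay along $\h_\R$, so $u'$ is entire. Expanding the square, we find
\[
\Psi=\frac{\varrho_0\hbar^2+\kappa\lambda_0^2}{2\tau}+\frac{\ve(\mu,\nu)}{\hbar\sigma}-\frac{B(-\mu)}{2\sigma}-\frac{\ve B(\nu)}{2\tau\sigma}\,.
\]
Hence the function $G'$ associated with $u'$ is a Gaussian average of total mass one:
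\[
G'=\Bigl(\frac\tau{i\kappa}\Bigr)^{-r/2}\int_{\cC_\zeta}\e\Bigl(-\frac{\kappa(\lambda-\lambda_0)^2}{2\tau}\Bigr)G_AG_B\,d\lambda .
\]

{\em Periodicity.} As functions of $\lambda$, the factors $u_A$, $u_B$ and $\e(-K\lambda^2/2\tau)$ are resonant for $\Lambda_\tau$. Their multipliers $(\chi(1),\chi(\tau))$ are
\[
(1,\e(\sigma-mh\hbar)),\qquad(\e(K\hbar/\tau),1),\qquad(\e(-K\hbar/\tau),\e(-K\hbar)).
\]
The product lies in $\cR(\tau,-2mh\hbar)$, so the integral does not depend on $\zeta$. For $\beta\in Q^\vee$ the shift $(\lambda,\mu)\mapsto(\lambda+\tau\beta,\mu-\sigma\beta)$ preserves $G_A$, $G_B$ and $\lambda-\lambda_0$. Thus $G'$ is $Q^\vee$-periodic in $-\ve\mu/\sigma$.

{\em Resonance.} As a function of $\mu$, the integral lies in $\cR(\sigma,\tau-mh\hbar)$. After division by $\e(\Psi)$ its multiplier is $\chi(1)=\e((mh\hbar-\tau)/\sigma)$, $\chi(\sigma)=1$. In the variable $-\ve\mu/\sigma$, with deformation parameter $\ve/\kappa$, this is the class $\cR(-1/\sigma,\ve\tau/\sigma-mh\ve/\kappa)$, as required.

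{\em Behaviour at infinity.} Write $\lambda=\lambda_1+\lambda_2\tau$, $\mu=\mu_1+\mu_2\sigma$ and $\nu=\nu_1\tau+\nu_2\sigma$ with real components. Then
\[
\xi_A=\lambda_2+\mu_2,\qquad\xi_B=\nu_2-\ve\lambda_1,\qquad\xi_C=\ve\mu_1-\nu_1 .
\]
Define real numbers $t_A,t_B$ by $\tau/\sigma=t_B-\ve t_A\tau$. Both are positive, since $t_A=-\ve\im(\tau/\sigma)/\im\tau$ and $t_B=\im(1/\sigma)/\im(1/\tau)$. For $\lambda=\lambda_0+z$ we get
\[
\xi_A=t_A\xi_C+O(1+|z|),\qquad\xi_B=t_B\xi_C+O(1+|z|).
\]
Moreover $t_A(-\hbar)+t_B(\ve\hbar/\tau)=\ve/\kappa$ is real. So the product of the weights in (K3) for $G_A$ and $G_B$ is at most $Ce^{C|z|}$. Choose $\cC_\zeta$ at bounded distance from $\lambda_0$. Then (K3) and (K4) for $G'$ follow as in Lemma \ref{l-comp}. Hence $u'=u_C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-mod}(ii)]
Let $f$ be the left hand side of \eqref{e-mod}, and let
\[
V_l(\lambda)=\e(-K\lambda^2/2\tau)\,U_l(\ve\lambda/\tau,-1/\tau,\ve\hbar/\tau).
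\]
The formula $\widetilde\Delta_{l,\kappa}=\sum t_\beta U_l$ becomes
\[
f(\lambda)=\sum_{w\in W}\sgn(w)\sum_{\beta\in Q^\vee}V_{wl}(\lambda+\beta).
\]
Thus $f$ is $Q^\vee$-periodic. It is fixed by the $t_\beta$, because $\Delta_{l,\kappa}$ is $Q^\vee$-periodic. It is also anti-invariant and vanishes on $\cA_\tau$. So $f\in E_\kappa(\tau,\hbar)$, and its coordinates in the basis $\Delta_{n,\kappa}$ are given by \eqref{e-orth}. We move the cycle to $\cC_\zeta/Q^\vee$ and unfold the sum over $\beta$. The covolume of $Q^\vee$ is $|P/Q^\vee|^{1/2}$, so the $n$-th coordinate is
\[
\frac{\e(-(\tau-mh\hbar)n^2/2\kappa)}{|P/Q^\vee|^{1/2}}\sum_w\sgn(w)\int_{\cC_\zeta}u(\lambda,\hbar n,\tau,\sigma,-\hbar)\,V_{wl}(\lambda)\,\cQ(\lambda,\tau)\,d\lambda .
\]
Put $\mu=\hbar n$ and $\nu=\hbar wl$. By \eqref{e-PiC}, the function $V_{wl}$ is $u_B\,\e(-K\lambda^2/2\tau)$ multiplied by
\[
(-1)^N\,\e\Bigl(-\frac{(1-\ve mh\hbar)\,l^2}{2\kappa\tau}+\frac{\ve\varrho_0\hbar^2}{\tau\sigma}\Bigr)\,\cQ\Bigl(\frac l\kappa,-\frac{\ve\tau}\sigma,\frac\ve\kappa\Bigr).
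\]
Now apply \eqref{e-modu}. The terms with $n^2$ and $l^2$ in the exponent cancel, and what remains is $C^\ve S^\ve_{n,l}$.
\end{proof}

\section{Special and limiting cases}

\subsection{The elliptic hypergeometric integral}
Let $R=A_1$ and $m=1$, and identify $\lambda,\mu$ with the numbers $(\alpha,\lambda),(\alpha,\mu)$. Let $\Gamma$ be the elliptic gamma function with moduli $\tau,\sigma$. The integral of \cite{FV3} is
\[
u^{\rm FV}=\e\Bigl(\frac{\lambda\mu}{2\hbar}\Bigr)\int k(z)\,\vartheta(\lambda+z,\tau)\vartheta(\mu+z,\sigma)\,dz,
\]
where
\[
k(z)=\frac{\Gamma(z-\hbar)}{\Gamma(z+\hbar)\,\vartheta(z+\hbar,\tau)\,\vartheta(z+\hbar,\sigma)}\,.
\]
The cycle in $\C/\Z$ passes above the points $\hbar-a\tau-b\sigma$, $a,b\in\Z_{\geq0}$, and below their negatives.

\begin{proposition}\label{p-FV}
For generic regular triples, $u^{\rm FV}=-2\pi i\,(\res_{z=\hbar}k)\,u$.
\end{proposition}

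\begin{proof}
We may assume that $\tau$ is large, and apply Proposition \ref{p-large}. Property (K1) follows from the quasi-periodicity of $\vartheta$, and the resonance relation in $\mu$ is \cite[Lemma 2.3]{FV3}. Under $\mu\mapsto\mu+n\sigma$ the ratio $\vartheta(\mu+z,\sigma)/\vartheta(\mu+\hbar,\sigma)$ is multiplied by $\e(n(\hbar-z))$. For $n\to+\infty$ we move the cycle down across $z=\hbar$; this gives (K4) with the stated constant. For $n\to-\infty$ we move it up across $z=-\hbar$; this gives the bound $C|\e(2n\hbar)|$ required in (K3).
\end{proof}

So in this case our functions $\Delta_{l,\kappa}$ are those of \cite{FV3}, up to a factor independent of $\lambda$ and $l$.

\subsection{Elliptic Macdonald polynomials}
Let $R$ and $m$ be arbitrary again. For a dominant weight $\varpi$ let $m_\varpi=\sum_{\nu\in W\varpi}X^\nu$. For $\hbar\in i\R_{>0}$, the Macdonald polynomial $P_\varpi$ with parameters $q_\alpha$ and $t_\alpha=q_\alpha^{m+1}$ is the unique element of $m_\varpi+\sum_{\varpi'<\varpi}\C\,m_{\varpi'}$ which is orthogonal to all $m_{\varpi'}$, $\varpi'<\varpi$, for the pairing
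\[
\langle f,g\rangle=\text{constant term of }\ f(X)\,g(X^{-1})\prod_{\alpha\in R}\prod_{j=0}^m(1-q_\alpha^jX^\alpha).
\]
Its coefficients are rational in the $q_\alpha$, see \cite{M}.

Assume \eqref{e-ass}. For $\varpi\in P_+^{\kappa-(m+1)h}$ put $l=\varpi+(m+1)\rho$, and define the {\em elliptic Macdonald polynomial}
\[
P_{\varpi,\kappa}=\e\Bigl(\frac{(m+1)|R_+|\,\tau}{12}-\frac{\tau l^2}{2\kappa}\Bigr)\,
\frac{\Delta_{l,\kappa}(\lambda,\tau,\hbar)\,\cQ(\lambda,\tau)}{\Pi_0(\lambda,\tau)}\,.
\]
By Theorem \ref{t-mod}(i) it depends on $\tau$ only through $p=\e(\tau)$.

\begin{thm}\label{t-mac}\
\begin{enumerate}
\item[(i)] The functions $P_{\varpi,\kappa}$ are a basis of $\Theta_{\kappa-(m+1)h}(\tau)^W$.
\item[(ii)] As $p\to0$, we have $P_{\varpi,\kappa}=A_{\varpi,\kappa}(\hbar)\,P_\varpi+O(p)$ with $A_{\varpi,\kappa}(\hbar)\neq0$.
\end{enumerate}
\end{thm}

\begin{proof}
Part (i) is Theorem \ref{t-basis}(iii) combined with \eqref{e-E}. For (ii) we follow the derivation of the generalized Weyl formula in \cite{ES}, \cite{C}.

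For small $p$ we have $G=\phi/\Pi^o\cN$. So \eqref{e-Unu} gives
\[
U_\nu=A_\nu\,\e(N\tau/12+\tau\nu^2/2\kappa)\,X^{\nu-m\rho}\,\phi(\hbar\nu).
\]
Here $A_\nu\neq0$ does not depend on $\lambda,\tau$ and grows at most exponentially in $\nu\in Wl+\kappa Q^\vee$. The functions $\phi(\hbar\nu)$ are holomorphic at $p=0$ and uniformly bounded for bounded $\lambda$ and small $p$. For $\nu\notin Wl$ the number $(\nu^2-l^2)/2\kappa$ is a positive integer. Hence $P_{\varpi,\kappa}$ is holomorphic at $p=0$, and its value there is a non-zero multiple of
\[
P^0=\frac1J\sum_{w\in W}\sgn(w)\,\psi(w\lambda),
\]
where
\[
\psi=\sum_{\beta\in Q\cap\hat Q_+}\phi_\beta(\hbar l)X^{l-m\rho+\beta},\qquad
J=\prod_{\alpha>0}\prod_{j=-m}^m\sin\pi((\alpha,\lambda)+j\hbar_\alpha).
\]
By \eqref{e-sym}, the weights $\beta-m\rho$ with $\phi_\beta\neq0$ in this sum form a $W$-stable set. So they lie between $-m\rho$ and $m\rho$. Also $\phi_{2m\rho}=\prod_{\alpha>0}b_\alpha$, which does not vanish at $\hbar l$. Thus the numerator of $P^0$ is a Laurent polynomial whose exponents are at most $l+m\rho$, and this exponent occurs. The function $P^0$ is entire and $W$-invariant. It is therefore a Laurent polynomial, equal to a non-zero multiple of $m_\varpi$ plus lower terms.

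Let $J_0=\prod_{\alpha>0}\sin\pi(\alpha,\lambda)$. The weight function in the pairing is a multiple of $JJ_0$. So $\langle P^0,m_{\varpi'}\rangle$ is a multiple of the constant term of $\psi(X)\,(J_0m_{\varpi'})(X^{-1})$. The exponents of $\psi$ are at least $\varpi+\rho$, and those of $J_0m_{\varpi'}$ are at most $\varpi'+\rho$. So the constant term vanishes for $\varpi'<\varpi$. This proves (ii) for $\hbar\in i\R_{>0}$. The general case follows by analytic continuation in $\hbar$.
\end{proof}

\begin{thebibliography}{FTV}

\bibitem[C]{C} O. Chalykh, {\it Macdonald polynomials and algebraic integrability}, Adv. Math. 166 (2002), 193--259.

\bibitem[CE]{CE} O. Chalykh and P. Etingof, {\it Orthogonality relations and Cherednik identities for multivariable Baker--Akhiezer functions}, Adv. Math. 238 (2013), 246--289.

\bibitem[CV]{CV} O. Chalykh and A. Veselov, {\it Commutative rings of partial differential operators and Lie algebras}, Comm. Math. Phys. 126 (1990), 597--611.

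\bibitem[DK]{DK} P. Di Francesco and R. Kedem, {\it The non-stationary $\widehat{\mathfrak{gl}}_N$ affine Laumon function and its difference equation}, arXiv:2611.17719.

\bibitem[EK]{EK} P. Etingof and A. Kirillov Jr., {\it On the affine analogue of Jack and Macdonald polynomials}, Duke Math. J. 78 (1995), 229--256.

\bibitem[ESV]{ESV} P. Etingof, O. Schiffmann and A. Varchenko, {\it Traces of intertwiners for quantum groups and difference equations}, Lett. Math. Phys. 62 (2002), 143--158.

\bibitem[ES]{ES} P. Etingof and K. Styrkas, {\it Algebraic integrability of Macdonald operators and representations of quantum groups}, Compositio Math. 114 (1998), 125--152.

\bibitem[EV]{EV} P. Etingof and A. Varchenko, {\it The orthogonality and qKZB-heat equation for traces of $U_q(\mathfrak g)$-intertwiners}, Duke Math. J. 128 (2005), 83--117.

\bibitem[FTV]{FTV} G. Felder, V. Tarasov and A. Varchenko, {\it Monodromy of solutions of the elliptic quantum Knizhnik--Zamolodchikov--Bernard difference equations}, Internat. J. Math. 10 (1999), 943--975.

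\bibitem[FV1]{FV1} G. Felder and A. Varchenko, {\it The q-deformed Knizhnik--Zamolodchikov--Bernard heat equation}, Comm. Math. Phys. 221 (2001), 549--571.

\bibitem[FV2]{FV2} G. Felder and A. Varchenko, {\it q-deformed KZB heat equation: completeness, modular properties and $\mathrm{SL}(3,\Z)$}, Adv. Math. 171 (2002), 228--275.

\bibitem[FV3]{FV3} G. Felder and A. Varchenko, {\it Hypergeometric theta functions and elliptic Macdonald polynomials}, Int. Math. Res. Not. 2004, no. 21, 1037--1055.

\bibitem[F]{F} W. Fulton, {\it Introduction to toric varieties}, Princeton University Press, 1993.

\bibitem[K]{K} V. Kac, {\it Infinite dimensional Lie algebras}, third edition, Cambridge University Press, 1990.

\bibitem[LNS]{LNS} E. Langmann, M. Noumi and J. Shiraishi, {\it Basic properties of non-stationary Ruijsenaars functions}, SIGMA 16 (2020), 105.

\bibitem[M]{M} I. G. Macdonald, {\it Affine Hecke algebras and orthogonal polynomials}, Cambridge University Press, 2003.

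\bibitem[RSV]{RSV} E. Rains, Y. Sun and A. Varchenko, {\it Affine Macdonald conjectures and special values of Felder--Varchenko functions}, arXiv:1610.01917.

\bibitem[Sha]{Sha} Sh. Shakirov, {\it Elliptic generalization of Cherednik--Macdonald--Mehta identities}, arXiv:2605.25908.

\bibitem[Shi]{Shi} J. Shiraishi, {\it Affine screening operators, affine Laumon spaces, and conjectures concerning non-stationary Ruijsenaars functions}, arXiv:1903.07495.

\bibitem[S1]{S1} Y. Sun, {\it Traces of intertwiners for quantum affine $\mathfrak{sl}_2$ and Felder--Varchenko functions}, Comm. Math. Phys. 347 (2016), 573--653.

\bibitem[S2]{S2} Y. Sun, {\it Traces of intertwiners for quantum affine algebras and difference equations (after Etingof--Schiffmann--Varchenko)}, arXiv:1609.09038.

\bibitem[Z]{Z} Al. B. Zamolodchikov, {\it Conformal symmetry in two dimensions: an explicit recurrence formula for the conformal partial wave amplitude}, Comm. Math. Phys. 96 (1984), 419--422.

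\end{thebibliography}

\end{document}
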